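\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\dg{\mathsf d}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\om{\omega}
\def\si{\sigma}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\x{\times}
\def\gv{\mathrm{gv}}
\let\on=\operatorname

\title{On the discontinuous cohomology of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the classifying space of smooth transversely oriented foliations of codimension one. It is proved that the Godbillon--Vey homomorphism $\pi_3(X)\to\R$ has an additive section on whose image the Whitehead product vanishes. Hence any two real numbers are the Godbillon--Vey periods of a smooth foliation of $S^3\x S^3$. This answers the rationality question in the negative and shows that Morita's discontinuous invariant $H_6(X,\Z)\to\La^2_\Q\R$ is onto. If $M$ is a closed connected manifold with $\chi(M)=0$ and $\dim M\le 8$, it is proved that every class in $H^3(M,\R)$ is the Godbillon--Vey class of a foliation of $M$.
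\end{abstract}
\maketitle

\section{Introduction}

Let $X=B\overline\Ga_1$ be Haefliger's classifying space for smooth transversely oriented foliations of codimension one, and let $\gv\in H^3(X,\R)$ be the Godbillon--Vey class. Denote by $G$ the group of compactly supported diffeomorphisms of $\R$, with the discrete topology.

The continuous cohomology of diffeomorphism groups was studied by Bott \cite{B} and Losik \cite{L}, and for closed manifolds it has been described by Nariman \cite{N} in terms of Gelfand--Fuks theory. This paper concerns classes of the discrete groups which that theory does not see. The square of $\gv$ is zero, since its degree is odd. But $\gv$ is also a map $X\to K(\R,3)$, where $\R$ is discrete, and so it defines Morita's \emph{discontinuous invariants} \cite{Mo}
$$
\gv_k:H_{3k}(X,\Z)\to H_{3k}(K(\R,3),\Z)=\La^k_\Q\R .
$$
Morita asked whether they are surjective. For $k=1$ this is Thurston's theorem \cite{T1}; see \cite{KMM} for additive sections. For $k=2$ it leads to the \emph{rationality question} (see \cite{Mo}, \cite{Gh}, \cite{Ts}). If a foliation of $S^3\x S^3$ has Godbillon--Vey periods $a,b$, then $\gv_2$ takes the value $a\wedge b$ on it. Must $a$ and $b$ be linearly dependent over $\Q$? Two results point to a positive answer. By Gelfand, Feigin and Fuks \cite{GFF}, the ratio $a:b$ is constant in smooth families of foliations. By Tsuboi \cite{Ts}, the corresponding ratio is rational for transversely piecewise linear foliations. To our knowledge, no foliation with $\gv_2\ne0$ was known.

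We prove that the answer is negative. There is a homomorphism $s:\R\to\pi_3(X)$ such that $\gv(s(a))=a$ and all Whitehead products $[s(a),s(b)]$ vanish (Theorem \ref{main}). It follows that every pair $(a,b)$ occurs on $S^3\x S^3$. More generally, every class in $H^3(M,\R)$ is a Godbillon--Vey class when $M$ is closed and connected, $\chi(M)=0$ and $\dim M\le8$ (Corollary \ref{cor1}). The invariant $\gv_2$ is onto, and it gives epimorphisms of $H_6(\on{Diff}_+\R,\Z)$ and $H_5(\on{Diff}_+S^1,\Z)$ onto $\La^2_\Q\R$ (Corollary \ref{cor2}). We do not settle Morita's question for $k\ge3$.

The idea of the proof is as follows. The product $[s(a),s(b)]$ is biadditive and alternating, so it does not change when $(a,b)$ is moved by $\on{SL}_2(\Q)$. A Euclidean algorithm drives $(a,b)$ to zero at an exponential rate. We represent the successive products, and the homologies between them, by diffeomorphisms that tend rapidly to the identity. All of them can then be placed in disjoint intervals of one line, and the resulting telescoping sum shows that the product is zero. The infinite repetition used here goes back to Mather \cite{M1}. The principle that inverting $1-\text{shift}$ on rapidly decreasing sequences forces linearity over $\R$ also appears in Clausen and Scholze's theory of gaseous modules \cite{CS}.

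Section \ref{prel} recalls Mather's theorem and introduces a group $\cH$ of families of small diffeomorphisms. In section \ref{cycles} we construct small cycles with prescribed Godbillon--Vey number and prove that $\cH$ is perfect. Section \ref{pairing} contains the vanishing theorem for alternating pairings (Theorem \ref{euclid}) and the proof of the main results.

Throughout, smooth means $C^\infty$, diffeomorphisms preserve orientation, groups are discrete, and homology has integer coefficients. We write $\tau_a$ for the translation of $\R$ by $a$, and $\|g\|_r$ for the uniform $C^r$-norm of $g-\on{id}$ on $\R$.

\section{Preliminaries}\label{prel}

\subsection{Primitive classes and transgression}\label{prim}
Let $A$ be a group and $k>0$. A class $x\in H_k(A)$ is \emph{primitive} if the diagonal of $A$ takes it to $x\x1+1\x x$. Denote the group of such classes by $P_k(A)$. If $f,f':A\to A'$ are homomorphisms with commuting images, then
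\begin{equation}\label{add}
(ff')_*x=f_*x+f'_*x\qquad(x\in P_k(A)).
\end{equation}
In particular, a primitive class of a finite product of groups is zero if its projections to the factors are zero. The functor $P_k$ commutes with directed unions, and $P_2(A)=H_2(A)$ if $A$ is perfect.

Let $1\to A\to E\to Q\to1$ be an extension in which $A$ is perfect and $E$ acts trivially on $H_2(A)$. Then the Hochschild--Serre spectral sequence gives a natural transgression $d^3:H_3(Q)\to H_2(A)$. In the normalized bar complex, every class of $H_3(Q)$ is the image of a chain $\hat\zeta$ of $E$ whose boundary lies in $A$, and $d^3$ takes it to the class of $\partial\hat\zeta$.

\subsection{The space $X$ and the group $G$}
Let diffeomorphisms of $\R$ act on forms by $g\cdot\theta=(g^{-1})^*\theta$, and put
$$
u(g)=\log(g^{-1})',\qquad \om(g,h)=u(g)\;g\cdot du(h).
$$
Then $u$ is a 1-cocycle with values in functions, and $\om$ is a 2-cocycle with values in 1-forms. The form $\om(g,h)$ is zero if $g$ or $h$ is a translation.

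Every diffeomorphism of $\R$ acts trivially on $H_*(G)$, since on a compact interval it agrees with an element of $G$. Placing supports side by side makes $H_*(G)$ a ring.

\begin{theorem}[\cite{M2}, \cite{T2}; see also \cite{B}, \cite{Gh}]\label{mather}
The group $G$ is perfect and $X$ is 2-connected. There is a map $BG\to\Omega X$ which induces an isomorphism of $H_*(G)$ onto the Pontrjagin ring $H_*(\Omega X)$. On $\pi_3(X)=H_2(G)$ the class $\gv$ is a nonzero multiple of the class of the cocycle $\int_\R\om$.
\end{theorem}

\begin{lemma}\label{eight}
If $\alpha,\beta\in\pi_3(X)=H_2(G)$ commute in the ring $H_*(G)$, then $8[\alpha,\beta]=0$ in $\pi_5(X)$.
\end{lemma}

\begin{proof}
We use standard facts from \cite{W}. Put $Y=\Omega X$ and let $\theta\in\pi_4(Y)$ be adjoint to $[\alpha,\beta]$. By Samelson's formula its Hurewicz image is $\pm(\alpha\beta-\beta\alpha)=0$. Since $Y$ is simply connected and the first two stable stems are $\Z/2$, the class $4\theta$ is stably trivial. The group $\pi_6(\Sigma^2Y)$ is stable, and the kernel of $\pi_5(\Sigma Y)\to\pi_6(\Sigma^2Y)$ is generated by Whitehead products. So $4\Sigma\theta=\sum[x_i,y_i]$ with $x_i,y_i\in\pi_3(\Sigma Y)=H_2(Y)$.

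Taking Hurewicz images in $H_4(\Omega\Sigma Y)$, we get $\sum x_i\otimes y_i=\sum y_i\otimes x_i$. The Whitehead product is skew on $\pi_3$, hence $8\Sigma\theta=0$. The evaluation map $\Sigma Y\to X$ takes $\Sigma\theta$ to $[\alpha,\beta]$.
\end{proof}

\subsection{Families of diffeomorphisms}\label{fam}
An \emph{index set} is a set $T$ with a function $w:T\to[1,\infty)$ such that every set $\{w\le C\}$ is finite. A \emph{map} of index sets is an injection $f:T'\to T$ for which $w\circ f-w'$ is bounded. Two families indexed by $T$ are identified if they agree outside a finite set, and each assertion about families is meant outside a finite set.

A real family is \emph{rapid} if it is $O(w^{-N})$ for all $N$. For a positive family $b$ we write $a\ll b$ if $a=O(b^N)$ for all $N$.

Given countably many rapid families $a^{(i)}$, there is a positive rapid family $\la$ with $a^{(i)}\ll\la$ for all $i$, and $\la$ can be taken to be a non-increasing function of $w$. Indeed, choose $w_1<w_2<\dots\to\infty$ so that $|a^{(i)}|\le w^{-n^2}$ for $i\le n$ and $w\ge w_n$, and put $\la=w^{-n}$ for $w_n\le w<w_{n+1}$.

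Denote by $\cE=\cE(T)$ the group of families $g$ of diffeomorphisms of $\R$ such that $\|g\|_r$ is rapid for every $r$. For a positive rapid family $\rho$, let $\cH^\rho$ be the subgroup of families supported in $[-\rho,\rho]$. Let $\cH=\cH(T)$ be the union of all the $\cH^\rho$. It is a normal subgroup of $\cE$. Maps of index sets act on these groups by pull-back. Since $\|g\|_r\le(2\rho)^N\|g\|_{r+N}$ on $\cH^\rho$, we have
\begin{equation}\label{flat}
\|g\|_r\ll\rho\qquad(g\in\cH^\rho,\ r\ge0).
\end{equation}

Let $g\in\cE$, let $\la$ be rapid with $\|g\|_r\ll\la$ for all $r$, and let $\chi$ be a smooth function which is locally constant outside a compact set. Then
\begin{equation}\label{cut}
y\mapsto y+\chi(y/\la)(g(y)-y)
\end{equation}
belongs to $\cE$. So on $\cH^\rho$ conjugation by $g$ agrees with conjugation by an element of $\cH$. Hence \emph{$\cE$ acts trivially on $H_*(\cH)$}.

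A chain of $\cH$ involves finitely many families, so it can be evaluated at almost every $t\in T$. In this way a class $x\in H_k(\cH)$ gives a family of classes $x_t\in H_k(G)$.

The next lemma allows primitive classes to be moved by maps that are not small.

\begin{lemma}\label{move}
Let $x\in P_k(\cH^\rho)$.
\begin{enumerate}
\item If $c$ is a positive family with $c$ and $1/c$ bounded, conjugation by $y\mapsto cy$ fixes the image of $x$ in $H_k(\cH)$.
\item Let $\la,\la'$ be rapid, $\rho\ll\la$ and $\la'\ge\la+3\rho$. Let $K\subset\cH$ consist of the families supported in $[\la/2,\infty)$. Then the conjugates of $x$ by $\tau_\la$ and by $\tau_{\la'}$ are equal in $H_k(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $m=\lceil\rho^{-1/2}\rceil$ and $\gamma(y)=c^{1/m}y+3\rho$. The intervals $\gamma^l[-\rho,\rho]$, $0\le l\le m$, are disjoint and lie within $O(\rho^{1/2})$ of $0$. The slopes of these $\gamma^l$ and their inverses are bounded. So
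$$
\Phi(g)=\prod_{0<l<m}\gamma^lg\gamma^{-l}
$$
is a homomorphism $\cH^\rho\to\cH$. We have $c^{1/m}-1=O(\rho^{1/2})$. Cutting $\gamma$ off at a rapid scale $\la\gg\rho$ as in \eqref{cut}, we get an element of $\cH$ that agrees with $\gamma$ on these intervals. It conjugates $g\,\Phi(g)$ to $\Phi(g)\,\gamma^mg\gamma^{-m}$. By \eqref{add},
$$
x+\Phi_*x=\Phi_*x+\gamma^m_*x,
$$
so $x=\gamma^m_*x$. Finally, $\gamma^m$ is $y\mapsto cy$ followed by a rapid translation, which acts trivially.

(2) Put $m=\lfloor(\la'-\la)/3\rho\rfloor$ and let $\gamma$ be the translation by $(\la'-\la)/m\in[3\rho,6\rho]$. It agrees on $[3\la/4,\la'+\la]$ with a family supported in $[\la/2,\la'+2\la]$ whose $C^r$-norm is $O(\rho\la^{-r})$. This family lies in $K$. Apply the same argument in $K$ to the conjugate of $x$ by $\tau_\la$.
\end{proof}

\section{Cycles on diffeomorphism groups}\label{cycles}

\subsection{Periodic diffeomorphisms}
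Let $P$ be the group of diffeomorphisms of $\R$ commuting with $\tau_1$. Then $B=\int_0^1\om$ is a real 2-cocycle on $P$. Let $\hat P$ be the group of diffeomorphisms which are the identity near $-\infty$ and agree with an element of $P$ near $+\infty$. We have an extension $1\to G\to\hat P\to P\to1$. Since $\tau_1$ is central in $P$, we can define
$$
D_0:H_2(P)\to H_2(G),\qquad D_0z=d^3([\tau_1]\x z).
$$
This extension is the one used in \cite{M2}.

\begin{lemma}\label{value}
For $z\in H_2(P)$ we have $\langle\int_\R\om,D_0z\rangle=\langle B,z\rangle$.
\end{lemma}

\begin{proof}
Consider the cochain $b_y=\int_{-\infty}^y\om$ on $\hat P$. Since $\om$ is a cocycle, $\delta b_y=c_y$, where
$$
c_y(f,g,h)=\int_{f^{-1}(y)}^y\om(g,h).
$$
The same formula defines a cocycle $c_y$ on $P$; up to conventions it is the Godbillon--Vey cocycle of $\on{Diff}\R$ written down in \cite{L}. Let $\hat\zeta$ be a chain as in \ref{prim} for the class $[\tau_1]\x z$. For large $y$,
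$$
\Bigl\langle\int_\R\om,\partial\hat\zeta\Bigr\rangle=\langle b_y,\partial\hat\zeta\rangle=\langle c_y,\hat\zeta\rangle=\langle c_y,[\tau_1]\x z\rangle .
$$
On $[\tau_1|g|h]-[g|\tau_1|h]+[g|h|\tau_1]$ the cocycle $c_y$ takes the value $\int_{y-1}^y\om(g,h)=B(g,h)$.
\end{proof}

\subsection{The cycles $z(a)$}\label{za}
Put
$$
u_+(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
u_-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad
\dg(v)=\begin{pmatrix}v&0\\0&v^{-1}\end{pmatrix},
$$
and let $R(a)$ be the rotation through the angle $\pi a$. For small $a\ne0$ put $p=-\tan(\pi a/2)$, $q=\sin\pi a$, $\ep=|a|^{1/2}$ and $v=(1+\ep)^{1/2}$. Then
$$
R(a)=u_+(p)u_-(q)u_+(p),
$$
$$
u_+(p)=[\dg(v),u_+(p/\ep)],\qquad u_-(q)=[\dg(v^{-1}),u_-(q/\ep)].
$$
So $R(a)$ is a product of three commutators of matrices within $O(|a|^{1/2})$ of the identity. This expression gives a 2-chain $C(a)$ with $\partial C(a)=[R(a)]$, whose entries are fixed words in those matrices. For $a=0$ we take all the matrices to be the identity.

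The universal cover of $\on{SL}_2(\R)$ acts on the universal cover $\R$ of $\R P^1=\R/\Z$. We identify matrices near the identity with their lifts near the identity, so that $R(a)$ acts as $\tau_a$. For $k=1,2$ define a homomorphism $\phi_k$ into $P$ by $\phi_k(g)(y)=k^{-1}g(ky)$. Then $\phi_kR(ka)=\tau_a$, and therefore
$$
z(a)=\phi_2C(2a)-\phi_1C(a)
$$
is a 2-cycle of $P$. These cycles are a variant of Thurston's construction \cite{T1}; compare \cite{KMM}.

\begin{lemma}\label{linear}
There is a constant $\kappa\ne0$ such that $\langle B,z(a)\rangle=3\kappa a$ for all small $a$.
\end{lemma}

\begin{proof}
The universal cover of $\on{SL}_2(\R)$ is contractible and $H^2(\mathfrak{sl}_2,\R)=0$. By van Est's theorem, $\phi_1^*B=\delta F$ for a smooth function $F$. Since $B$ vanishes on translations, $F(R(a))=\kappa a$ for some $\kappa$.

The Lie algebra cocycle of $B$ is $\int_0^1(\xi'\eta''-\eta'\xi'')\,dy$. For $\xi=\cos2\pi y$ and $\eta=\sin2\pi y$ it is nonzero, and it equals $\pm dF([\xi,\eta])=\pm2\pi\kappa$. So $\kappa\ne0$.

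The form $\om$ is natural under dilations, hence $\phi_2^*B=2\phi_1^*B$. Thus $\langle B,z(a)\rangle=2F(R(2a))-F(R(a))=3\kappa a$.
\end{proof}

\subsection{Periodic families}
Let $\hat\cE$ be the group of pairs $(\hat g,g)\in\cE\x\cE$ such that, for some positive rapid $\rho$, the family $\hat g$ is the identity on $(-\infty,-\rho]$ and equals $g$ on $[\rho,\infty)$. By \eqref{cut}, projection to $g$ gives an extension
\begin{equation}\label{ext}
1\to\cH\to\hat\cE\to\cE\to1,
\end{equation}
and $\hat\cE$ acts trivially on $H_*(\cH)$. For a positive rapid family $\ell$, let $\cP_\ell$ be the centralizer of $\tau_\ell$ in $\cE$.

We need Herman's theorem (\cite{H}, Annexe; see also \cite{HRT}). There is a number $\alpha$ such that every $f\in P$ near the identity has the form
\begin{equation}\label{herman}
f=\tau_\mu[\psi,\tau_\alpha],\qquad \mu\in\R,\ \psi\in P,
\end{equation}
where $(\mu,\psi)$ depends smoothly on $f$ and equals $(0,\on{id})$ for $f=\on{id}$. In particular, for every $r$ there are $r'$ and $C$ such that $|\mu|+\|\psi\|_r\le C\|f\|_{r'}$ whenever $\|f\|_{r'}\le1/C$.

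\begin{lemma}\label{perfect}
The group $\cH$ is perfect.
\end{lemma}

\begin{proof}
Let $g\in\cH^\rho$. Put $\ell=3\rho$ and
$$
\bar g=\prod_{l\in\Z}\tau_\ell^lg\tau_\ell^{-l},\qquad \hat g=\prod_{l\ge0}\tau_\ell^lg\tau_\ell^{-l}.
$$
Then $\bar g\in\cP_\ell$, and $(\hat g,\bar g)$ is a lift of it to $\hat\cE$. Choose a lift $(\hat\tau,\tau_\ell)$ of $\tau_\ell$ with $\hat\tau=\tau_\ell$ on $[-\rho,\infty)$. The commutator of these lifts is $g$.

The group $\hat\cE/[\cH,\cH]$ is a central extension of $\cE$ by $H_1(\cH)$. So the commutator with a lift of $\tau_\ell$ is a homomorphism $\cP_\ell\to H_1(\cH)$, and it takes $\bar g$ to the class of $g$. It remains to show that $\bar g\in[\cP_\ell,\cP_\ell]$.

Put $f(y)=\ell^{-1}\bar g(\ell y)$. By \eqref{flat}, $\|f\|_r\ll\rho$ for all $r$. Hence in \eqref{herman} we have $\mu\ll\rho$ and $\|\psi\|_r\ll\rho$. By \ref{za}, $\tau_\mu$ is a product of three commutators of elements of $P$ whose norms are again $\ll\rho$. Return to the period $\ell$. This multiplies $C^r$-norms by at most a power of $1/\ell$, and it turns $\tau_\alpha$ into $\tau_{\alpha\ell}$. So all the entries of the four commutators lie in $\cP_\ell$.
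\end{proof}

Thus \eqref{ext} has a transgression, and we put
$$
D:H_2(\cP_\ell)\to H_2(\cH),\qquad Dz=d^3([\tau_\ell]\x z).
$$
The chain $\hat\zeta$ of \ref{prim} can be chosen over $\cP_\ell$. Evaluating it at $t$ and rescaling the period to $1$, we see that
\begin{equation}\label{term}
(Dz)_t=D_0z_t,
\end{equation}
where $z_t\in H_2(P)$ is the rescaled value of $z$.

\subsection{A congruence subgroup}
Let $I=I(T)$ be the space of real families which are $O(e^{-cw})$ for some $c>0$. For finitely many $a_i\in I$ and all sufficiently small $c>0$, the element $\ep=e^{-cw}$ of $I$ satisfies $a_i/\ep\in I$. We call such an $\ep$ a \emph{common divisor} of the $a_i$.

Let $\Ga=\Ga(T)$ be the group of families $g$ in $\on{SL}_2(\R)$ such that $g-1$ has entries in $I$. Let $\Delta$ be its diagonal subgroup. Every element of $\Ga$ is uniquely of the form $u_-(b)\dg(v)u_+(a)$ with $a,b\in I$ and $v\in1+I$. The next calculation is modelled on the theory of Dennis--Stein symbols \cite{DS}.

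\begin{lemma}\label{symbols}
The map $H_2(\Delta)\to H_2(\Ga)$ is onto.
\end{lemma}

\begin{proof}
The group $\Delta$ acts on $u_\pm(I)$ by multiplication by all elements of $1+I$. Using a common divisor, we see that the $u_\pm(a)$ are commutators. They generate $\Ga$, so $\Ga$ is perfect. Let $E$ be the quotient of its universal central extension by the image of $H_2(\Delta)$. The preimage $\tilde\Delta$ of $\Delta$ in $E$ is abelian. Since $E$ is perfect, it suffices to show that $E\to\Ga$ splits.

First we lift $u_+(I)$. Its preimage $U$ is abelian. Indeed, the commutator pairing $k(a,a')$ is biadditive and satisfies $k(ca,ca')=k(a,a')$ for $c\in1+I$. Adding the equations for $c=1+\ep$ and $c=1-\ep$ gives $2k(\ep a,\ep a')=0$, and every pair in $I$ has the form $(2\ep a,\ep a')$.

For $h\in\Delta$, the operator $h-1$ on $U$ kills the kernel of $U\to I$. So it defines $\varphi_h:I\to U$, and $\varphi_h((h'-1)a)=\varphi_{h'}((h-1)a)$. The sum $U'$ of the images of the $\varphi_h$ maps onto $I$. Consider an element $\sum\varphi_{h_i}(a_i)$ of $U'$. Choose $h'$ so that $h'-1$ acts on $I$ as a common divisor $\ep$ of the $a_i$. Then this element is $\varphi_{h'}(a)$ with $a=\sum(h_i-1)(a_i/\ep)$. Its image in $I$ is $\ep a$, which vanishes only if $a=0$. So $U'\to I$ is an isomorphism. We get a $\Delta$-equivariant homomorphism $x_+:I\to E$ lifting $u_+$, and in the same way one $x_-$ lifting $u_-$.

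For $a,b\in I$ put $v=1+ab$, and define a lift $H(a,b)\in\tilde\Delta$ of $\dg(v)$ by
$$
x_+(a)x_-(b)=x_-(b/v)\,H(a,b)\,x_+(a/v).
$$
Conjugating by $\tilde\Delta$, and using the additivity of $x_\pm$, we obtain
\begin{gather}
H(ca,b)=H(a,cb)\qquad(c\in1+I),\label{h1}\\
H(a+a',b)=H(a',b/v)H(a,b),\qquad H(a,b+b')=H(a,b)H(a/v,b').\label{h2}
\end{gather}
Take $c=1+\ep$ in \eqref{h1}, with any $\ep\in I$, and expand both sides by \eqref{h2}. This gives
$$
H(\ep a,b/v)=H(a/v,\ep b)=H(a,\ep b/v).
$$
The map $b\mapsto b/(1+ab)$ is a bijection of $I$. Hence $H(\ep a,b)=H(a,\ep b)$ for all $a,b,\ep\in I$.

Therefore $\eta(1+p)=H(\ep,p/\ep)$ does not depend on the common divisor $\ep$ of $p$, and $H(a,b)=\eta(1+ab)$. The second formula of \eqref{h2}, with $a=\ep$, shows that $\eta:1+I\to\tilde\Delta$ is a homomorphism. So $x_-(I)\,\eta(1+I)\,x_+(I)$ is closed under multiplication. It maps bijectively onto $\Ga$, and this is the required splitting.
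\end{proof}

\section{The main pairing}\label{pairing}

\subsection{Alternating pairings}
Let $\N=\{0,1,\dots\}$. Make $T\x\N$ an index set by $w(t,l)=w(t)+l$. We denote by $\si$ both the map $(t,l)\mapsto(t,l+1)$ and the pull-back along it.

\begin{lemma}\label{shift}
If $x\in P_k(\cH(T\x\N))$ and $\si_*x=x$, then $x=0$.
\end{lemma}

\begin{proof}
Choose $\rho$ to be a non-increasing function of $w$, so that $\si\cH^\rho\subset\cH^\rho$. We may take it so large that $x$ comes from a primitive class of $\cH^\rho$, again denoted by $x$, with $\si_*x=x$ in $H_k(\cH^\rho)$. Choose a rapid $\la\gg\rho$.

Fix a vector field supported in $[-2,2]$ which is positive on $(-1,1)$, equals $\partial_y$ near $0$, and equals $(1-y)^2\partial_y$ near $1$. Let $\varphi_u$ be its flow, and put
$$
h(y)=\la\,\varphi_{3\rho/\la}(y/\la).
$$
Then $\|h\|_r=O(\rho\la^{-r})$, so $h\in\cH$. The intervals $h^i[-\rho,\rho]$, $i\ge0$, are disjoint and converge to the point $\la$. For $g\in\cH^\rho$ and $p\in T\x\N$ put
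$$
\Sigma(g)_p=\prod_{i\ge0}h_p^i\,g_{\si^ip}\,h_p^{-i}.
$$

We check that $\Sigma(g)\in\cH$. Near $1$ the flow consists of M\"obius maps. So on a fixed neighbourhood of $0$ each derivative of $\varphi_u$, $u\ge0$, is bounded by a polynomial in $u$, and the same holds for the inverse on the image. Write $w=w(p)$. The $i$th factor then has $C^r$-norm at most
$$
C_r\bigl((1+i)/\la_p\bigr)^{K_r}\|g_{\si^ip}\|_r .
$$
For large $w$, both $1+i$ and $1/\la_p$ are at most $1/\rho(w+i)$. By \eqref{flat}, the bound is $O(\rho(w+i))$. Hence the infinite product is smooth, it is supported in $[-\la,\la]$, and its norms are rapid.

Thus $\Sigma:\cH^\rho\to\cH$ is a homomorphism, and
$$
\Sigma(g)=g\cdot h\,\Sigma(\si g)\,h^{-1},
$$
where the two factors have disjoint supports. By \eqref{add}, in $H_k(\cH)$ we have $\Sigma_*x=x+\Sigma_*\si_*x=x+\Sigma_*x$. So $x=0$.
\end{proof}

A \emph{natural pairing} of degree $k$ is a system of biadditive maps
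$$
\beta:I(T)\x I(T)\to P_k(\cH(T)),
$$
one for each index set $T$, which satisfy $\beta(a,a)=0$ and commute with pull-back along maps of index sets.

\begin{theorem}\label{euclid}
Every natural pairing is zero.
\end{theorem}

\begin{proof}
Since $I$ is a vector space over $\Q$, the pairing factors through $\La^2_\Q I$. So $\beta(Av)=\beta(v)$ for $v\in I\x I$ and $A\in\on{SL}_2(\Q)$.

The group $\on{SL}_2(\Q)$ is dense in $\on{SL}_2(\R)$, which is transitive on $\R^2\setminus0$. By compactness of the unit circle, there is a finite set $\mathcal A\subset\on{SL}_2(\Q)$ such that every $v\in\R^2$ satisfies $|Av|\le|v|/2$ for some $A\in\mathcal A$.

Let $(a,b)\in I(T)\x I(T)$. Put $v_{t,0}=(a_t,b_t)$ and $v_{t,l+1}=A_{t,l}v_{t,l}$, where $A_{t,l}\in\mathcal A$ is chosen so that the length is at least halved. Then $v\in I(T\x\N)^2$. Put $x=\beta(v)$, so that $\si_*x=\beta(\si v)$.

The finitely many sets $S_A=\{(t,l):A_{t,l}=A\}$ partition $T\x\N$, and $\cH(T\x\N)$ is the product of the groups $\cH(S_A)$. On $S_A$ we have $\si v=Av$. So the primitive class $\si_*x-x$ has zero projection to each factor, and therefore it is zero. By Lemma \ref{shift}, $x=0$. Pulling back along $t\mapsto(t,0)$, we get $\beta(a,b)=0$.
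\end{proof}

\subsection{An additive family of cycles}
From now on $\ell=e^{-\sqrt w}$. Applying $\phi_k$ and rescaling the period from $1$ to $\ell$, we get homomorphisms $\Ga\to\cP_\ell$, again denoted by $\phi_k$.

If $f:T'\to T$ is a map of index sets, the ratio of $\ell\circ f$ to the period $\ell'$ of $T'$ is bounded above and below. Dilation by this ratio is an automorphism of \eqref{ext}. By Lemmas \ref{move}(1) and \ref{perfect}, it acts trivially on $H_2(\cH)$. Hence the maps $D\phi_k$ commute with pull-back.

For $a\in I$, the chain $C(a)$ of \ref{za} is a chain of $\Ga$, and $z(a)$ is a cycle of $\cP_\ell$. Put
$$
S(a)=Dz(a)\in H_2(\cH).
$$
For the same reason as above, $S$ commutes with pull-back.

\begin{lemma}\label{additive}
The map $S:I\to H_2(\cH)$ is additive.
\end{lemma}

\begin{proof}
Let $\{a,b\}\in H_2(\Delta)$ be the class of the torus defined by the commuting elements $\dg(e^a)$ and $\dg(e^b)$. For $k=1,2$, the map $(a,b)\mapsto D\phi_k\{a,b\}$ is a natural pairing of degree 2. So it is zero by Theorem \ref{euclid}. These classes generate $H_2(\Delta)=\La^2\Delta$. By Lemma \ref{symbols}, $D\phi_k=0$ on all of $H_2(\Ga)$.

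The chain $e(a,b)=C(a)+C(b)-C(a+b)-[R(a)|R(b)]$ is a cycle of $\Ga$. Since $\phi_2R(2a)=\phi_1R(a)$, we have
$$
z(a)+z(b)-z(a+b)=\phi_2e(2a,2b)-\phi_1e(a,b).
$$
Apply $D$.
\end{proof}

\subsection{The commutator}
Let $x,x'\in H_2(\cH)$. By Lemma \ref{perfect} they are primitive, so they come from primitive classes of some $\cH^\rho$. Choose a rapid $\la\gg\rho$. Define $x*x'\in H_4(\cH)$ as the image of $x\x x'$ under the homomorphism
$$
\cH^\rho\x\cH^\rho\to\cH,\qquad(g,g')\mapsto g\cdot\tau_\la g'\tau_\la^{-1}.
$$

The group $K$ of Lemma \ref{move}(2) commutes with $\cH^\rho$. So that lemma shows that two choices $\la_1,\la_2$ both give the same result as $\la_1+\la_2$. Any two choices of representatives of $x,x'$ agree in some larger $\cH^\rho$. Hence $x*x'$ is well defined. It is biadditive and commutes with pull-back. Moreover,
\begin{equation}\label{prod}
(x*x')_t=x_t\,x'_t\quad\text{in the ring }H_*(G).
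\end{equation}

\begin{lemma}\label{commute}
For all $a,b\in I$ we have $S(a)*S(b)=S(b)*S(a)$.
\end{lemma}

\begin{proof}
The translation $\tau_\la$ acts trivially on $H_*(\cH)$. So the diagonal of $\cH$ takes $x*x'$ to
$$
(x*x')\x1+x\x x'+x'\x x+1\x(x*x').
$$
Therefore $x*x'-x'*x$ is primitive. By Lemma \ref{additive},
$$
\beta(a,b)=S(a)*S(b)-S(b)*S(a)
$$
is a natural pairing of degree 4. Apply Theorem \ref{euclid}.
\end{proof}

\subsection{The proof of the main results}
We now return from families to single diffeomorphisms.

\begin{theorem}\label{main}
There is a homomorphism $s:\R\to\pi_3(X)$ such that $\gv(s(a))=a$ and $[s(a),s(b)]=0$ in $\pi_5(X)$ for all $a,b\in\R$.
\end{theorem}

\begin{proof}
For small real $a$ put $s_0(a)=D_0z(a)\in H_2(G)$. We claim that
\begin{equation}\label{local}
s_0(a+b)=s_0(a)+s_0(b),\qquad s_0(a)s_0(b)=s_0(b)s_0(a)
\end{equation}
for all sufficiently small $a,b$. Otherwise there are counterexamples $(a_j,b_j)$, $j\ge1$, with $|a_j|,|b_j|\le e^{-j}$. They form elements $a,b\in I(T)$, where $T=\{1,2,\dots\}$ and $w(j)=j$. By \eqref{term} we have $S(a)_j=s_0(a_j)$, and similarly for $b$ and $a+b$. Lemmas \ref{additive} and \ref{commute}, with \eqref{prod}, now show that $(a_j,b_j)$ satisfies \eqref{local} for large $j$. This is a contradiction.

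So $s_1(a)=Ns_0(a/N)$, for a large integer $N$, is a well defined homomorphism $\R\to H_2(G)=\pi_3(X)$. Any two of its values commute in $H_*(G)$. By Lemma \ref{eight},
$$
[s_1(a),s_1(b)]=8[s_1(a/8),s_1(b)]=0 .
$$
By Theorem \ref{mather} and Lemmas \ref{value} and \ref{linear}, $\gv(s_1(a))=ca$ with $c\ne0$. Put $s(a)=s_1(a/c)$.
\end{proof}

\begin{corollary}\label{cor1}
Let $M$ be a closed connected manifold with $\chi(M)=0$, and let $u\in H^3(M,\R)$. Assume that $\dim M\le8$, or that the periods of $u$ span a space of dimension at most $2$ over $\Q$. Then $u$ is the Godbillon--Vey class of a smooth transversely oriented foliation of $M$ of codimension one. In particular, this holds for every class in $H^3(S^3\x S^3,\R)$.
\end{corollary}

\begin{proof}
Write $u=\sum_{i=1}^ma_iu_i$, where the $a_i$ form a basis of the group of periods and the $u_i$ are integral classes. By Serre's theorem on odd spheres, there are $N>0$ and a map $M\to(S^3)^m$ whose $i$th component pulls the generator back to $Nu_i$.

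Let $Z\subset(S^3)^m$ be the wedge of the factors together with all their pairwise products. It is the 8-skeleton, and it is the whole product if $m\le2$. So in both cases the map can be deformed into $Z$. The 6-cells of $Z$ are attached by Whitehead products. By Theorem \ref{main}, the classes $s(a_i/N)$ extend to a map $Z\to X$.

We obtain a Haefliger structure on $M$ with trivial normal bundle and Godbillon--Vey class $u$. Since $\chi(M)=0$, its normal bundle embeds in $TM$. By Thurston's theorem \cite{T3}, the structure is then homotopic to a foliation.
\end{proof}

\begin{corollary}\label{cor2}
The invariant $\gv_2:H_6(X)\to\La^2_\Q\R$ is onto. So are the induced homomorphisms
$$
H_6(\on{Diff}_+\R)\to\La^2_\Q\R,\qquad H_5(\on{Diff}_+S^1)\to\La^2_\Q\R,
$$
where the second is obtained by applying $\gv_2$ to total spaces of flat circle bundles.
\end{corollary}

\begin{proof}
The map $S^3\x S^3\to X$ extending $s(a)\vee s(b)$ has invariant $a\wedge b$. This proves the first claim. The map $B\on{Diff}_+\R\to X$ is a homology isomorphism \cite{S}, which gives the second.

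Compose $S^3\x S^3\to X$ with a map $S^3\x S^2\x S^1\to S^3\x S^3$ of degree one. We get a 5-cycle in the free loop space of $X$. By \cite{T2}, it is homologous to the cycle defined by a flat, topologically trivial circle bundle. The total space of this bundle has invariant $\pm a\wedge b$.
\end{proof}

Whether $\gv_k$ is onto for $k\ge3$ remains open. This would follow from the vanishing of the higher Whitehead products of the classes $s(a)$. To apply Theorem \ref{euclid} to them, one would have to move chains that are not cycles, and Lemma \ref{move} does not provide this.

\begin{example}
For every $\theta\in\R$, let $\mathcal F_\theta$ be a foliation of $S^3\x S^3$ with periods $(1,\theta)$. In a smooth family of foliations the product of $\gv$ and its derivative is zero \cite{GFF}. So the ratio of the periods is constant as long as $\gv\ne0$. By Corollary \ref{cor1}, this rigid invariant nevertheless takes every value. For irrational $\theta$, the class of $\mathcal F_\theta$ in $H_6(X)$ has infinite order, although $H^6(W_1,\R)=0$ for the Lie algebra $W_1$ of formal vector fields.
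\end{example}

\begin{example}
Let $\varphi,\psi:\R\to\Q$ be linearly independent $\Q$-linear maps. Let $c$ be the Godbillon--Vey 3-cocycle of $\on{Diff}_+\R$. By Corollary \ref{cor2}, the cup product $(\varphi\circ c)\cup(\psi\circ c)$ is a nontrivial rational 6-cocycle of this group.
\end{example}

\end{document}
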